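\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\const}{\mathrm{const}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[An invisible satellite operation]{Can a satellite operation be invisible to the HOMFLY-PT polynomial?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a satellite operation that takes every non-trivial knot to a non-trivial knot with unknotting number one and HOMFLY-PT polynomial $1$. The Khovanov homology of this satellite detects the unknot, although its Jones polynomial is constant.
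\end{abstract}

\maketitle

\section{Introduction}

Hedden and Watson \cite{HW} proved that Khovanov homology distinguishes the unknot from all knots of tangle unknotting number one. They deduced that the Khovanov homology of a satellite $P(K)$ detects whether $K$ is trivial, for a large class of patterns $P$. Kronheimer and Mrowka \cite{KM} later removed the hypothesis on the knot. Behind these results lies the question of whether the Jones polynomial \cite{Jones1985} already does the same work. We show that it does not, even for the knots and satellites considered in \cite{HW}, and even if it is replaced by the HOMFLY-PT polynomial $H$ \cite{HOMFLY,PT}.

\begin{theorem}\label{thm:main}
Let $I$ be the trivial tangle with two oppositely oriented vertical strands. There is a two-string tangle $Z$ with incompressible boundary such that
\begin{itemize}
\item $Z=I$ in the HOMFLY-PT skein module;
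\item joining the two top ends of $Z$, and the two bottom ends, gives the unknot;
\item one crossing change turns $Z$ into $I$.
\end{itemize}
\end{theorem}

Putting $Z$ in place of the clasp of a Whitehead double has the following effect, where $U$ denotes the unknot.

\begin{corollary}\label{cor:satellite}
There is a pattern $P\subset S^1\times D^2$ of wrapping number two such that
\begin{itemize}
\item $P(U)=U$;
\item if $K$ is non-trivial, then $P(K)$ is non-trivial and has unknotting number one;
\item $H(P(K))=1$ for every knot $K$.
\end{itemize}
In particular, infinitely many knots of unknotting number one have trivial HOMFLY-PT polynomial, and hence trivial Jones and Alexander polynomials.
\end{corollary}

The first two properties give the hypotheses of \cite[Corollary 2]{HW}. So the reduced Khovanov homology of $P(K)$ has rank one only when $K$ is trivial, while its graded Euler characteristic is always $1$.

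The proof of Theorem \ref{thm:main} uses two coefficients, $s$ and $t$, of three-string tangles. Brunnian modifications give operations that multiply the values of $t$ and act almost affinely on the ratios $s/t$. An explicit tangle in a spherical shell removes the non-planar part of the skein module, which allows these operations to be iterated. Their constants are complicated and we never compute them. Instead, an argument with valuations shows that iterating the operations along large trees solves the one affine equation that we need.

These results should be compared with the links with trivial Jones polynomial of Eliahou, Kauffman and Thistlethwaite \cite{EKT}, and with the knots of \cite{Baader,EF}, for which one-variable specializations of $H$ are trivial modulo an integer. Bigelow \cite{Bigelow} and Ito \cite{Ito} showed that a kernel of the whole Hecke algebra representation would give a knot with $H=1$. We use only the known kernel of the Burau representation \cite{LP,Moody}. Ren \cite{Ren} recently found an annular knot of wrapping number four whose Kauffman bracket has annular degree at most two, and the cancellation in Section \ref{sec:shell} is of a similar kind. Corollary \ref{cor:satellite} contradicts the unknot detection claimed in the preprint \cite{CC}.

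Our argument is indirect and does not produce a manageable diagram. Any knot as in the corollary has more than $24$ crossings \cite{TS}. The method does not extend to the Kauffman polynomial or to the higher colored Jones polynomials, and we leave those cases open.

\section{Tangles and skein modules}

Let $R=\bZ[a^{\pm1},z^{\pm1}]$ and $R_0=\bZ[a^{\pm2},z^{\pm2}]$. All tangles are oriented. We impose the relation $a^{-1}L_+-aL_-=zL_0$ and give a trivial circle the value $\delta=(a^{-1}-a)/z$, so that a link has value $\langle L\rangle=\delta H(L)$. For a knot, $H\in R_0$. The skein module of a ball with $n$ incoming and $n$ outgoing ends is free over $R$, with a basis consisting of one layered tangle for each of the $n!$ matchings \cite{Turaev}. Spans and dimensions are taken over $\bQ(a,z)$. The \emph{Jones specialization} is $a=q^{-2}$, $z=q-q^{-1}$.

We allow tangles in the complement of several balls in $S^3$, called \emph{holes}. The outside of an ordinary tangle counts as a hole. Filling the holes defines a multilinear form on their skein modules. A boundary sphere is \emph{incompressible} if it is so in the complement of the strands. If a knot is cut into pieces with incompressible boundaries along spheres that each meet it at least four times, then its group contains a non-abelian free group, and it is non-trivial.

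\subsection*{Two strings}
Let $E$ be the crossingless tangle consisting of a cup and a cap. Then $I,E$ is a basis, and $E^2=\delta E$ under stacking. The \emph{cap closure} joins the two top ends and the two bottom ends. The \emph{braid closure} joins top to bottom. If $\tau$ is the vertical full twist with positive crossings, then
\[
\tau^n=a^{2n}I+b_nE,\qquad b_n=(1-a^{2n})/\delta,\qquad b_1=az=-a^2b_{-1}.
\]
This planar expansion is the basis of the calculus of matched diagrams \cite{ALM,Jaeger}.

Write $\gamma(T)$ for the coefficient of $E$ in $T$. Call $T$ \emph{admissible} if its cap closure is the unknot. In that case $T=I+\gamma(T)(E-\delta I)$.

Let $\rho(T)$ be $T$ with a positive full twist added between its two right-hand ends, so that $\rho(I)=I$ and $\rho^{\pm1}(E)=a^{\pm2}E+b_{\pm1}I$. Let $K(T)$ be the cap closure of $\rho(T)$. For admissible $T$ this is a knot, and
\begin{equation}\label{eq:K}
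H(K(T))=1+az(1-\delta^2)\gamma(T).
\end{equation}
In particular $\gamma(T)\in azR_0$.

\begin{lemma}\label{lem:ops}
If $\gamma$ and $\gamma'$ are values taken on admissible tangles, then so are $\gamma+\gamma'-\delta\gamma\gamma'$ and $a^{-2}(a^2-1-z^2)\gamma$.
\end{lemma}

\begin{proof}
For the first, stack the two tangles. For the second, let $\gamma=\gamma(T)$ and put $T'=\rho^{-1}\big(\rho(E)\cdot\rho^{-1}(T)\big)$. In the braid closure of $T'$ the outer twist can be undone and the other two cancel. This leaves the cap closure of $T$, which is the unknot. Expanding gives
\[
T'=E+a^{-2}(a^2-1-z^2)\gamma\,(I-\delta E).
\]
Now rotate $T'$ by a quarter turn and reverse its orientation.
\end{proof}

\begin{lemma}\label{lem:incomp}
\begin{enumerate}
\item A compressible admissible tangle is a power of $\tau$.
\item Suppose that a two-string tangle has no closed components, and that one of its two coefficients is non-zero and divisible by $\delta$ in $R$. Then it is incompressible.
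\item Suppose that the boundary of a hole with six ends is compressible. Then the functionals on its skein module obtained by filling all the other holes span a space of dimension at most two.
\end{enumerate}
\end{lemma}

\begin{proof}
A compressible two-string tangle without closed components is a rational tangle with local knots. If its cap closure is trivial, there are no local knots and the rational tangle is a vertical twist. This proves (1).

At $a=1$, $\gamma(T)$ is the Conway polynomial of the braid closure. If $T$ is compressible and this polynomial vanishes, then the braid closure of the underlying rational tangle has determinant zero. So that tangle is $I$, and $\gamma(T)=0$. The other coefficient is symmetric, and (2) follows.

In (3), a compressing disk separates two ends from four, by parity. After the other holes are filled, the tangle is therefore a one-string tangle beside a two-string tangle, in a fixed position.
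\end{proof}

\subsection*{Three strings}
Take six alternately oriented ends on a circle, in three consecutive pairs $A,B,C$. We use the same notation for both choices of orientation. There are five crossingless tangles:
\begin{itemize}
\item $x_0$, which caps all three pairs;
\item $x_A,x_B,x_C$, each of which caps only the pair named;
\item $u$, which caps none of the three pairs.
\end{itemize}
They are part of a basis, and their span $\TL$ has codimension one. For $y\in\TL$, let $s(y)$ be the coefficient of $x_A$ and let $t(y)$ be the coefficient of $u$. Put $w(y)=s(y)/t(y)$ when $t(y)\neq0$.

Adding a cap at $A$ turns a two-string tangle $Z$ into a three-string tangle $\widehat Z$, positioned so that $\widehat I=x_0$ and $\widehat E=x_A$. Put $\sigma=x_A-\delta x_0$. Let $\kappa(y)$ be the link obtained by closing $y$ with a copy of $x_B$ on the outside.

\begin{definition}
A \emph{state} is a three-string tangle $y$ whose class lies in $\TL$ and for which $\kappa(y)$ is the unknot.
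\end{definition}

For example, $x_A$ is a state. Attaching an admissible tangle $T$ to the neighboring ends of $C$ and $A$ in $x_A$ gives a state $y(T)$ with
\begin{equation}\label{eq:leaf}
s(y(T))=1-\delta\gamma(T),\qquad t(y(T))=\gamma(T).
\end{equation}
Attaching $\tau$ to the pair $B$ of a state gives a state, and multiplies $s$ and $t$ by $a^2$. Finally, if a state lies in the span of $x_0$ and $x_A$, then evaluating its closure shows that $s\equiv1\pmod\delta$, so $s\neq0$.

\section{A tangle in a spherical shell}\label{sec:shell}

\begin{proposition}\label{prp:shell}
There is a tangle $g$ in $S^2\times[0,1]$, with six ends on each boundary sphere, with the following properties.
\begin{enumerate}
\item $g(y)\in\TL$ for every three-string tangle $y$.
\item $g(\widehat Z)$ has a split cap at $A$, and $\kappa(g(\widehat Z))$ is isotopic to the cap closure of $Z$.
\item Closing $g$ on the outside by $\kappa$ gives a trivial three-string tangle.
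\item $s(g\sigma)=\Delta$, where $\Delta=\delta^3z^2(1+z^2)(2+z^2)$.
\item The functional $t\circ g$ is non-zero in the Jones specialization.
\end{enumerate}
\end{proposition}

\begin{proof}
We draw $g$ in an annulus as a ring of three blocks $A,B,C$. A block is a three-string tangle whose ends, in cyclic order, are $\ell,i_1,i_2,r,o_2,o_1$. The ends $i_1,i_2$ go to the inner boundary and $o_1,o_2$ go to the outer boundary. The end $r$ is joined to the end $\ell$ of the next block. Three crossingless diagrams do not join $o_1$ to $o_2$:
\[
L=\{\ell i_1,\ i_2o_1,\ ro_2\},\quad
L'=\{\ell o_1,\ i_1o_2,\ i_2r\},\quad
M=\{\ell o_1,\ i_1i_2,\ ro_2\}.
\]
Each of our blocks will be a combination of crossingless diagrams. Let $\alpha,\beta,\eta$ be its coefficients of $L,L',M$.

For block $A$, start with $\{\ell i_1,\ i_2r,\ o_1o_2\}$. Attach $\tau^2$ to the ends $\ell,o_1$ and $\tau^{-2}$ to the ends $o_2,r$. If $i_1$ is joined to $i_2$, the twists cancel and leave $\{\ell r,\ o_1o_2\}$.

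For the other blocks, view $(i_1,i_2,r)$ as the bottom and $(\ell,o_1,o_2)$ as the top. A subscript $j$ places a two-string tangle on positions $j,j+1$, and left factors lie on top. Let $\cap$ be the cap on positions $2,3$. For $n=\pm1$, the tangle $\cap\,\tau_1^n\tau_2^n$ is rational. Bending one of its ends defines a rational tangle $S$ with $\cap\,S_1\simeq\cap\,\tau_1^n\tau_2^n$. Put
\[
k_n=S_1\tau_2^{-n}\tau_1^{-n}.
\]
By construction, joining $o_1$ to $o_2$ in $k_n$ leaves $\{\ell i_1,\ i_2r\}$. Expanding the twists gives $S=a^{2n}\big((1+z^2)I+b_nE\big)$, so
\[
k_n=a^{2n}(1+z^2+b_nE_1)(a^{-2n}+b_{-n}E_2)(a^{-2n}+b_{-n}E_1).
\]
Here $L=1$, $L'=E_1E_2$ and $M=E_1$. Block $B$ is $k_1$. Block $C$ is $k_{-1}$ turned over about the radial axis, with all orientations reversed if necessary. This preserves crossing signs and exchanges $L$ with $L'$.

Put $Q=-z^2(1+z^2)$. Using $b_1b_{-1}=-z^2$ and $b_1+b_{-1}=-\delta z^2$, we find
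\[
\begin{array}{c|ccc}
 &\alpha&\beta&\eta\\ \hline
A&-b_2&a^{-4}b_2&b_2b_{-2}\\
B&a^{-2}(1+z^2)&-z^2&\delta Q\\
C&-z^2&a^2(1+z^2)&\delta Q
\end{array}
\]

(1) Expand $g$ into crossingless annular diagrams. Every term other than $LLL$ and $L'L'L'$ caps two adjacent inner ends. Such a term has image in $\TL$, since $I$ and $E$ span the two-string skein module. The two remaining terms differ by a rotation of order three. This rotation acts trivially on the one-dimensional quotient by $\TL$, because $\bQ(a,z)$ has no primitive cube root of unity. So (1) follows from
\[
\alpha_A\alpha_B\alpha_C+\beta_A\beta_B\beta_C=0.
\]

(2) The inner cap at $A$ passes to an outer cap at $A$, as noted above. The closure $\kappa$ then caps the outer pairs of both $B$ and $C$. These two blocks reduce to $\{\ell i_1,\ i_2r\}$, which gives the cap closure of $Z$.

(3) The outer cap at $B$ removes block $B$, and $\kappa$ glues blocks $C$ and $A$ along three ends. The braid in block $C$ now abuts the inner sphere and can be ignored. What remains is two rational tangles, namely $S$ together with $\tau^2$, and $\tau^{-2}$. They are joined by one strand, and each has three ends on the sphere. Such a tangle is trivial.

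(4) Write $\xi=\alpha+\beta$. With an inner cap at $A$, only blocks $B$ and $C$ remain. Tracing the nine pairs of diagrams gives
\begin{align*}
s(gx_0)&=(\xi_B+\delta\eta_B)(\xi_C+\delta\eta_C),\\
s(gx_A)&=\delta\eta_B\eta_C+\xi_B\eta_C+\eta_B\xi_C+\delta(\alpha_B\beta_C+\beta_B\alpha_C).
\end{align*}
Since $a^2+a^{-2}=2+\delta^2z^2$, we have $\xi_B+\xi_C=2-\delta^2Q$. Therefore
\begin{align*}
s(g\sigma)&=(1-\delta^2)(\delta\eta_B\eta_C+\xi_B\eta_C+\eta_B\xi_C)-\delta(\alpha_B\alpha_C+\beta_B\beta_C)\\
&=2\delta Q(1-\delta^2)-\delta Q(2+\delta^2z^2)=\Delta.
\end{align*}

(5) Set $q=\sqrt{-1}$. Then $\delta=\eta_B=\eta_C=0$, $\xi_B=\xi_C=1$ and $\eta_A=16$. A term of $g(x_B)$ gives $u$ with no closed circle only if $A$ or $C$ contributes $M$. It does so whenever $A$ contributes $M$ and each of $B,C$ contributes $L$ or $L'$. Hence $t(gx_B)=\eta_A\xi_B\xi_C=16$.
\end{proof}

\section{Brunnian moves}

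A \emph{test} is an arc on the boundary of a hole that joins two oppositely oriented ends and misses the others. A filling of the hole \emph{contains} the test if one of its strands is parallel to that arc in the complement of the remaining strands. The \emph{band} of a test is its product with a short collar of the boundary, so its two sides are initial segments of strands.

Let $\cT$ be a non-empty set of disjoint tests. Choose a ball $D^2\times[0,1]$ that meets the tangle in vertical strands, and meets the band of each test of $\cT$ in one or more vertical strips. A \emph{$\cT$-move} inserts in this ball a pure braid that treats each strip as a single strand, and that becomes trivial when any one strip is deleted.

If a filling contains a test of $\cT$, its band is a finger that can be retracted through the ball. The move then has no effect on the link type. This remains true in the presence of other moves, provided that they meet that band only in strips. These moves are a form of the commutator and clasper moves of \cite{Habiro,Stanford}.

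The \emph{Jones space} of a hole is its space of $U_q(\mathfrak{sl}_2)$-invariant tensors over $\bQ(q)$. It has the crossingless diagrams as a basis, and the Jones spaces on the two sides of a sphere are dual to each other.

\begin{lemma}\label{lem:move}
Let $\Theta$ be a tangle with holes and without closed components, and let $\cT$ be as above. For each hole choose a vector $v_i$ in its Jones space, outside the span of the fillings that contain a test of $\cT$. Then some $\cT$-move changes the value of $\Theta$ on $(v_i)$.
\end{lemma}

\begin{proof}
Apply the idempotent $I-E/\delta$ along each test. The $v_i$ remain non-zero, and the change caused by any $\cT$-move is unaffected. Put $q=e^h$ and rescale each $v_i$ to have a non-zero limit at $h=0$. In this limit $\Theta$ contracts classical $\mathfrak{sl}_2$-invariant tensors, and each band carries the adjoint representation. Every Jacobi diagram drawn on $\Theta$ then has a numerical weight \cite{BN}. A leg on a band stands for the sum over its two sides.

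A chord between two strands acts as their transposition minus $\frac12$, and the complete contractions span the dual of the space of invariant tensors. So some chord diagram, drawn outside the bands, has non-zero weight. Add an isolated chord $c_0$, which multiplies the weight by $\frac32$.

A rung between two adjoint lines acts by an invertible operator $\Omega$ with three eigenvalues, so the identity is a combination of $\Omega,\Omega^2,\Omega^3$. We can therefore join $c_0$ to each other chord, and to each band, by one, two or three rungs, keeping the weight non-zero. This gives a connected diagram with a leg on every band. While it has a cycle, use the IHX relation to bring a leg onto the cycle, and the STU relation to open the cycle. We arrive at a tree of non-zero weight with a leg on every band.

Number its legs $0,\dots,d$. Choose a thin ball in which short arcs or strips around these legs are vertical. Let $A_{0j}$ be the standard pure braid generators, and form the iterated commutator of $A_{01},\dots,A_{0d}$ bracketed according to the tree. It becomes trivial when any strand is deleted, so it defines a $\cT$-move. Up to a scalar, $A_{0j}$ acts as $1+2h\Omega_{0j}+O(h^2)$, where $\Omega_{0j}$ is the chord. So the move changes the value by $\pm(2h)^d$ times the weight of the tree, plus $O(h^{d+1})$.
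\end{proof}

The ball in this proof can be chosen to miss finitely many other disjoint bands, as well as thin balls chosen earlier.

\begin{proposition}\label{prp:gates}
There are tangles with holes that define the following operations. The inputs are states $y_1,y_2,y_3$, a three-string tangle $p$ with $\kappa(p)$ the unknot, an admissible tangle $T$, and an integer $k$. Write $s_i=s(y_i)$ and $t_i=t(y_i)$.
\begin{enumerate}
\item There is an admissible tangle $Z=Z(y_1,y_2,y_3;p)$, one crossing change away from $I$, with
\begin{equation}\label{eq:Z}
\gamma(Z)=\lambda_0(p)t_1t_2t_3+\lambda_1(p)s_1t_2t_3+\lambda_2(p)t_1s_2t_3+\lambda_3(p)t_1t_2s_3.
\end{equation}
\item There is a state $Y=Y(y_1,y_2,y_3;p,T,k)$ with
\begin{equation}\label{eq:Y}
\begin{aligned}
t(Y)&=a^{2k}\gamma(T)\,c(p)\,t_1t_2t_3,\\
s(Y)&=s_0+\Delta\gamma(Z)+a^{2k}\gamma(T)\,c'(p)\,t_1t_2t_3.
\end{aligned}
\end{equation}
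\end{enumerate}
Here $s_0=s(gx_0)$, and $\lambda_i,c,c'$ are linear functionals with values in $R$. They satisfy $\lambda_i(x_0)=0$ for all $i$, $\lambda_i(x_A)\ne0$ for $i=1,2,3$, $c(x_0)=c(x_A)=0$ and $c(u)\neq0$.
\end{proposition}

\begin{proof}
To add a \emph{bead} to a tangle, take a hole together with a closure of it, and form the connected sum of an arc of the closure with a strand. If the filling closes up to the unknot, the bead disappears. We also write $A,B,C$ for the planar tests joining those pairs.

(1) Add five beads to $I$. Holes $1,2,3,4$ have six ends and closure $\kappa$. Hole $5$ has four ends and the cap closure. For $i=1,2,3$, let $\cT_i$ consist of the tests in the following table, and apply Lemma \ref{lem:move} to the vectors shown.
\[
\begin{array}{c|ccccc}
\text{hole}&\text{outside}&i&j\in\{1,2,3\}\smallsetminus\{i\}&4&5\\ \hline
\text{tests}&\text{top arc}&B,C&A,B,C&B&\text{left arc}\\
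\text{vector}&\gamma&x_A&u&x_A&\tau
\end{array}
\]
This gives three moves $J_1,J_2,J_3$. Choose them in disjoint balls that meet the bands of all these tests only in strips. Perform all three, and fill the holes with $y_1,y_2,y_3,p,\tau$ to obtain $Z$.

The cap closure contains the top arc, so it undoes all three moves. Thus $Z$ is admissible. Changing a crossing of $\tau$ in hole $5$ also undoes them, and leaves $I$. For arbitrary fillings of holes $1,\dots,4$, the cap closure shows in the same way that
\begin{equation}\label{eq:Zgeneral}
Z=\delta^{-4}\langle\kappa y_1\rangle\langle\kappa y_2\rangle\langle\kappa y_3\rangle\langle\kappa p\rangle\,I+\gamma(Z)(E-\delta I).
\end{equation}
The multilinear function $\gamma(Z)$ vanishes if some $y_j$ contains $B$ or $C$, if two of them contain $A$, or if $p$ contains $B$. This proves \eqref{eq:Z} for all $y_j\in\TL$, and shows that $\lambda_i(x_0)=0$. When $y_i=x_A$, the two moves other than $J_i$ are undone. So $\lambda_i(x_A)\neq0$ by the choice of $J_i$.

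(2) By Proposition \ref{prp:shell}(3), the outside tangle $\kappa\circ g$ contains two disjoint tests. A vector of the Jones space that lies, for each of the two, in the span of the fillings containing it is a multiple of $\kappa\circ g$. The functional $t\circ g$ is not such a multiple: it is non-zero and kills $x_0$, while $\langle\kappa gx_0\rangle=\delta$. So there is a test $D$ contained in $\kappa\circ g$ for which $t\circ g$ lies outside the corresponding span.

Take $\widehat Z$ with holes $1,\dots,4$ unfilled. Add two small beads, with four-ended holes $6,7$ and cap closures. Apply Lemma \ref{lem:move} as follows.
\[
\begin{array}{c|ccccc}
\text{hole}&\text{outside}&1,2,3&4&6&7\\ \hline
\text{tests}&D&A,B,C&A&\text{left arc}&\text{top arc}\\
\text{vector}&t\circ g&u&u&E&I
\end{array}
\]
Perform the resulting move, fill the holes with $y_1,y_2,y_3,p,T,\tau^k$, and call the result $X$. Put $Y=g(X)$.

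In $\kappa(Y)$ the last move is undone, so $Y$ is a state by Proposition \ref{prp:shell}(1) and (2). The tests on the other holes show that
\[
X=\widehat Z+a^{2k}\gamma(T)\,t_1t_2t_3\,V(p),
\]
where $V$ is linear and kills $x_0$ and $x_A$. Put $c=t\circ g\circ V$ and $c'=s\circ g\circ V$. Then $c(u)\neq0$ by the choice of the move. Since $\widehat Z=x_0+\gamma(Z)\sigma$, Proposition \ref{prp:shell}(2) and (4) give \eqref{eq:Y}.
\end{proof}

\section{Tangles from the Burau kernel}

We need tangles $p$ for which $c(p)$ is small compared with $\lambda_1(p)$, with respect to various absolute values.

Take a box $D^2\times[0,1]$ containing six vertical bands, numbered $0,\dots,5$, and one further upward strand. Each band consists of an upward and a downward strand. Choose three disks in $D^2$:
\begin{itemize}
\item $D_1$ contains exactly the bands $1,\dots,5$;
\item $D_2$ contains exactly their five upward strands and the extra strand, and meets $D_1$ in a disk;
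\item $D_3$ contains exactly band $0$ and the extra strand, and misses $D_1$.
\end{itemize}
Let $\Phi$ be the full twist on $D_1$. Let $m$ be the braid in $D_3$ that pushes the extra strand around band $0$. The braids in $D_2$ that move only the extra strand form a free group $F=\langle u_1,\dots,u_5\rangle$ inside the braid group $B_6$ of $D_2$.

For $f\in F$ and $N\geq0$, put the braid $fmf^{-1}m^{-1}\,\Phi^N$ in the box. Close up bands $1,\dots,5$ through the standard cyclic five-strand braid. This gives a single band, and we number the passes in the order it visits them. Cut it between pass $5$ and pass $1$. Without introducing any knotting, lead the end after pass $5$ to the pair $C$, and lead the other end through the box, as band $0$, to the pair $B$. Then tie a small trefoil in the band after each of its six passes. Finally, join the extra strand to the pair $A$ so that it is a split cap when $f=1$.

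Call this tangle $p(N,f)$. Capping $B$ lets band $0$ retract, which makes $m$ trivial, and then the whole band retracts. So $\kappa(p(N,f))$ is the unknot. The tangle $p_0=p(0,1)$ is a state in the span of $x_0$ and $x_A$, so
\[
\lambda_i(p_0)=s(p_0)\lambda_i(x_A)\neq0\qquad(i=1,2,3).
\]

\begin{lemma}\label{lem:probe}
If $f\neq1$, then $p(N,f)$ is incompressible.
\end{lemma}

\begin{proof}
The band alone is an admissible tangle with knotted strands, so it is incompressible by Lemma \ref{lem:incomp}(1). A compressing disk would therefore separate the extra strand from the band. Then the loop $\omega=fmf^{-1}m^{-1}$, in the complement of the two strands of the band, would lie in the image $\Pi$ of the fundamental group of the boundary.

The group of this complement is $G*\langle y\rangle$, where $G$ is the group of the core of the band and $y$ is a meridian of the upward strand near $B$. The kernel of the projection to $G$ is freely generated by the elements $y_h=hyh^{-1}$, $h\in G$. For $j=0,\dots,5$, project $G$ onto the group of the $j$th trefoil by abelianizing the other summands. Define the \emph{type} of $h$ to be the set of $j$ for which the image of $h$ is not a power of the meridian.

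Sliding along the band back to $B$ shows that $u_i$ represents $y_{h_i}^{\pm1}$, where $h_i$ runs once through each of the trefoils $0,\dots,i-1$ and avoids the others. So $h_i$ and $mh_i$ have type $\{0,\dots,i-1\}$, and these ten elements are distinct. Thus $\omega$ is a non-trivial word in generators whose types are neither empty nor full.

On the other hand, $\Pi$ is generated by a meridian of the core, by $y$, and by the corresponding element $y_h$ at $C$, for which $h$ has full type. So $\Pi$ meets the kernel in a subgroup generated by elements $y_h$ of empty or full type. Hence $\omega\notin\Pi$.
\end{proof}

The Burau representation of $B_6$ is not faithful \cite{LP}. Its kernel consists of pure braids of exponent sum zero. Let $F_0$ be its intersection with $F$. If $F_0$ were trivial, the kernel would commute with $F$ and all its conjugates, which generate the pure braid group. It would then be central, which the exponent sum forbids. So $F_0$ is a non-trivial normal subgroup of $F$. Put $\zeta=z(1+z^2)(2+z^2)$.

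\begin{lemma}\label{lem:small}
\begin{enumerate}
\item There are non-trivial elements $f_1,f_2,\ldots\in F_0$ and an integer $r_0$ such that
\[
c(p(0,f_r)),\quad\lambda_i(p(0,f_r))-\lambda_i(p_0)\quad\in\quad\zeta^rz^{-r_0}\,\bZ[a^{\pm1},z]
\]
for all $r$ and $i$.
\item Let $R\to\bK$ be a homomorphism to a field with a non-archimedean absolute value. Suppose that $|a|=1<|z|$, and that $\delta$ and $\lambda_1(p_0)$ are non-zero in $\bK$. Then for $f\in F_0$, the element $\lambda_1(p(N,f))$ is non-zero in $\bK$ for large $N$, and $c(p(N,f))/\lambda_1(p(N,f))\to0$ as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A positive crossing of upward strands, divided by $a$, satisfies the Hecke relation $x^2=zx+1$. At each root of the monic square-free polynomial $\zeta$, this equation has two distinct solutions, both $24$th roots of unity. So $u_1^{12}\equiv1\pmod\zeta$ in the Hecke algebra over $\bZ[z]$. Taking iterated commutators shows that the normal subgroup of elements of $F$ congruent to $1$ modulo $\zeta^r$ is non-trivial. Two non-trivial normal subgroups of a free group intersect non-trivially, so we can choose such an element $f_r\neq1$ in $F_0$. The class of $p(0,f)$ is a fixed bilinear function of the classes of $f$ and $f^{-1}$, and $c(p_0)=0$. This proves (1).

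(2) Write $z=q-q^{-1}$. Identities in the skein module can be checked on the vector representation $V$ of $U_q(\mathfrak{gl}_n)$, with $a=q^{-n}$, for all large $n$ \cite{KosM}. The summands of $(V\otimes V^*)^{\otimes5}$ are indexed by pairs of partitions of the same size $j\leq5$. On such a summand $\Phi$ acts by $a^{-2j}q^{2e}$, where $e$ is the sum of the contents of the boxes of both partitions. The largest value of $e$ occurs only for the summand $V_0$ of highest weight $(5,0,\dots,0,-5)$, which has multiplicity one. Let $\theta_0$ be its eigenvalue. The projector onto $V_0$ is
\[
\Phi_\infty=\prod_{\theta\neq\theta_0}\frac{\Phi-\theta}{\theta_0-\theta},
\]
where $\theta$ runs over the eigenvalues. Let $p_\infty$ be obtained from $p(N,f)$ by replacing $\Phi^N$ with $\Phi_\infty$.

On $V_0$, the five upward strands lie in the symmetric power $S^5V$. So on $V_0\otimes V$, the six strands in $D_2$ lie in the isotypic components of shapes $(6)$ and $(5,1)$. There $B_6$ acts by the trivial and reduced Burau representations, twisted by a character \cite{Jones1987}. Hence $f$ fixes $V_0\otimes V$ pointwise. Since $m$ commutes with $\Phi_\infty$, the element $p_\infty$ is the same as for $f=1$. In particular it lies in the span of $x_0$ and $x_A$, and $c(p_\infty)=0$.

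On this span, $s$ is the scalar by which the band acts on the adjoint summand of $V\otimes V^*$. Crossings and twists of bands act on $V_0$ by monomials. Taking a quantum trace shows that $s(p_\infty)/s(p_0)$ is, up to a signed monomial,
\[
\frac{\dim_qV_0}{[n-1][n+1]}=\frac{d_5^2-d_4^2}{[n-1][n+1]}=\frac{d_4^2\,[n+9]}{[5]^2[n+1]},
\qquad d_j=\prod_{i=0}^{j-1}\frac{[n+i]}{[i+1]}.
\]
Here $[i]=(q^i-q^{-i})/z$ and $[n+i]=(a^{-1}q^i-aq^{-i})/z$.

Extend $\bK$ to contain $q$, chosen so that $|q|>1$. The factors above are non-zero in $\bK$, since $[n]=\delta$ and $|a|=1<|q|$. Moreover $|\theta|<|\theta_0|$ for $\theta\ne\theta_0$. So all these identities specialize to $\bK$, we have $\theta_0^{-N}p(N,f)\to p_\infty$, and $\lambda_1(p_\infty)\neq0$.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}

Suppose that the theorem is false. Then every tangle $Z$ from Proposition \ref{prp:gates} with $\gamma(Z)=0$ is compressible. By Lemma \ref{lem:incomp}(1) it is a power of $\tau$, and so it is $I$. Thus we have
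\begin{equation}\tag{$*$}\label{eq:H}
\text{if $Z=Z(y_1,y_2,y_3;p)$ and $\gamma(Z)=0$, then $K(Z)$ is the unknot.}
\end{equation}
We assume \eqref{eq:H} throughout this section and derive a contradiction. Call the tangles $p(N,f)$ with $f\neq1$ \emph{probes}.

\begin{lemma}\label{lem:c}
$c(p)\neq0$ for every probe $p$.
\end{lemma}

\begin{proof}
By \eqref{eq:leaf} and \eqref{eq:Z}, we can choose states $y_i=y(\tau^{n_i})$ with $t_i\neq0$ and $\gamma_0=\gamma(Z(y_1,y_2,y_3;x_A))\neq0$. Put $Y=Y(y_1,y_2,y_3;p,\tau,0)$. If $c(p)=0$, then $t(Y)=0$, so $Z=Z(Y,Y,Y;x_A)$ has $\gamma(Z)=0$. Cut $K(Z)$ along the boundaries of the three copies of $Y$ and of $p$. We show that all pieces have incompressible boundary, contrary to \eqref{eq:H}. For $p$ this is Lemma \ref{lem:probe}.

The piece between $p$ and $\partial Y$ defines a linear map to $\TL$. It sends $x_0$ to $\delta gx_0$, $x_A$ to $gx_0+\gamma_0g\sigma$, and $u$ to a vector with $t\neq0$. These three vectors are independent by Proposition \ref{prp:shell}(2) and (4). The pairing on $\TL$ is non-degenerate, so Lemma \ref{lem:incomp}(3) applies to both boundary spheres.

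For the outer piece, consider one of its three holes. Fill the other two with $(x_0,x_0)$, $(x_A,u)$ and $(u,u)$ in turn. By \eqref{eq:Z} and \eqref{eq:Zgeneral}, the resulting functionals on $\TL$ have the same span as $\langle\kappa(\cdot)\rangle$, $t$ and $s$. These are independent, so Lemma \ref{lem:incomp}(3) applies again.
\end{proof}

\subsection*{The ring of multipliers}
Let $\Gamma$ be the set of non-zero values of $\gamma$ on admissible tangles, and put $\Lambda=R[\Gamma^{-1}]$. For states $y,y'$, equation \eqref{eq:Z} gives
\begin{equation}\label{eq:pure}
\begin{aligned}
\gamma(Z(x_A,y,y';p))&=\lambda_1(p)t(y)t(y'),\\
\gamma(Z(y,x_A,y';p))&=\lambda_2(p)t(y)t(y').
\end{aligned}
\end{equation}
Together with \eqref{eq:leaf}, this has the following consequences.
\begin{itemize}
\item Any product of elements of $\Gamma$ divides an element of $\Gamma$.
\item The elements $t(y)$, $\lambda_1(p)$ and $\lambda_2(p)$ are units of $\Lambda$ whenever they are non-zero. So is $c(p)$ for every probe, by \eqref{eq:Y} and Lemma \ref{lem:c}.
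\item For every state, $t(y)\in azR_0$. This follows by comparing $y$ with $y(\tau)$ in \eqref{eq:pure}.
\end{itemize}
Let $y^-$ be $y(\tau^{-1})$ with $\tau$ attached at $B$. Then $t(y^-)=-t(y(\tau))$, so by \eqref{eq:pure} there are admissible tangles $T^\pm$ with $\gamma(T^-)=-\gamma(T^+)\ne0$. By Lemma \ref{lem:ops}, $\delta\gamma(T^+)^2\in\Gamma$, so $\delta$ is a unit of $\Lambda$.

By Lemma \ref{lem:small}(1), we can fix a probe $p_*=p(0,f_r)$ with $\lambda_1(p_*)\lambda_2(p_*)\neq0$. Since $\zeta$ divides $c(p_*)$, the element $\Delta$ is a unit of $\Lambda$ as well.

For a probe $p$, an admissible $T$ with $\gamma(T)\neq0$, and $k\in\bZ$, put
\[
\mu_i(p,T,k)=\frac{\Delta\,\lambda_i(p)}{a^{2k}\gamma(T)\,c(p)}\in\Lambda\qquad(i=1,2,3).
\]
Let $\cS$ be the multiplicative monoid generated by these elements, and let $\Lambda_0$ be the ring that it spans. Put $\mu_*=\mu_1(p_*,\tau,0)$ and $\varepsilon=\mu_*\,\mu_2(p_*,\tau,0)$. These are units of $\Lambda$, and $-\mu_*=\mu_1(p_*,\tau^{-1},1)$.

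\begin{lemma}\label{lem:units}
Every unit of $\Lambda$ that lies in $\Lambda_0$ is a unit of $\Lambda_0$. Moreover $R_0\subset\Lambda_0$.
\end{lemma}

\begin{proof}
First, $R$ and $\Lambda_0$ together generate $\Lambda$. Indeed, given $\gamma_0\in\Gamma$, choose $T$ with $\gamma(T)\in\Gamma$ divisible by $\gamma_0\Delta\lambda_1(p_*)$. Then $1/\gamma_0\in R\,\mu_1(p_*,T,0)$.

We claim that $\Lambda$ is integral over $\Lambda_0$. It suffices to show that every valuation ring $\cV$ of $\bQ(a,z)$ containing $\Lambda_0$ contains $R$. If not, let $1/\pi$ be the largest of $a^{\pm1},z^{\pm1}$ for this valuation, so that $\pi$ is a non-unit of $\cV$. The valuation ring $\cV[1/\pi]$ contains $R$ and $\Lambda_0$, and hence $\Lambda$. Its maximal ideal is $\bigcap_n\pi^n\cV$, and $\cV$ induces a rank one valuation on its residue field $\bK$.

We obtain a homomorphism $\Lambda\to\bK$ and a non-archimedean absolute value such that $|\cdot|\leq1$ on $\cS$, while $|a|$ and $|z|$ are not both $1$. Units of $\Lambda$ are non-zero in $\bK$. Each case is now impossible:
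\begin{itemize}
\item If $|a|\neq1$, then $\mu_1(p_*,\tau,k)$ is unbounded in $k$.
\item If $|a|=1>|z|$, then $\mu_1(p(0,f_r),\tau,0)$ is unbounded in $r$, by Lemma \ref{lem:small}(1).
\item If $|a|=1<|z|$, then $\mu_1(p(N,f_1),\tau,0)$ is unbounded in $N$, by Lemma \ref{lem:small}(2).
\end{itemize}
This proves the claim, and the statement about units follows.

In particular $\mu_*/\mu_1(p_*,T,k)=a^{2k}\gamma(T)/b_1$ lies in $\Lambda_0$. By Lemma \ref{lem:ops}, $\Lambda_0$ then contains $a^{\pm2}$ and $z^2$. It also contains $z^{-2}$, since $z^2$ is a unit of $\Lambda$.
\end{proof}

The next lemma says that elements of $\Lambda_0$ are very short sums of elements of $\pm\cS$. It rests on a relation in which one term outweighs all the others, as for the lopsided polynomials of \cite{Purbhoo}.

\begin{lemma}\label{lem:short}
Let $x\in\Lambda_0$. For all large $n$, the element $x\varepsilon^{-n}$ is a sum of at most $2^n$ elements of $\pm\cS$.
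\end{lemma}

\begin{proof}
Define a submultiplicative seminorm on $\Lambda_0\otimes\bC$ by letting $\|v\|$ be the infimum of $\sum|c_j|$ over all expressions $v=\sum c_j\nu_j$ with $\nu_j\in\cS$. Suppose that $\|1\|>0$. Then the completion is a non-zero commutative unital Banach algebra, so it has a character $\chi$, and $|\chi|\leq1$ on $\cS$. Now
\[
a^{2k}(1-a^{2n})\,\mu_1(p_*,\tau^n,k)=(1-a^2)\mu_*\qquad(n\neq0).
\]
Since $1-a^2=az\delta$, the right side is a unit of $\Lambda_0$ by Lemma \ref{lem:units}. So $|\chi(a^{2k}(1-a^{2n}))|$ is bounded away from zero. Varying $k$ forces $|\chi(a^2)|=1$, and varying $n$ then gives a contradiction.

Therefore $1=\sum c_j\nu_j$ with $\sum|c_j|<1$. This is a rational linear condition on the $c_j$, so we may take them to be rational. Clearing denominators gives integers with
\[
N=\sum n_j\nu_j,\qquad N'=\sum|n_j|<N.
\]

Choose finitely many elements of $\cS$, including the $\nu_j$, in terms of which $x$ and $\varepsilon^{-1}$ are integer polynomials. Regard these elements as variables, and put $\psi=\sum n_j\nu_j$. Then $x\varepsilon^{-n}$ is represented by a polynomial $\phi$ of degree $O(n)$ and $\ell^1$-norm $e^{O(n)}$.

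Divide the coefficients by $N$, rounding toward zero, to write $\phi=N\phi'+\phi''$. Set aside the remainder $\phi''$ and repeat with $\psi\phi'$, which has the same value as $N\phi'$. Each step multiplies the norm by at most $N'/N$, so the process ends after $O(n)$ steps. All remainders have degree $O(n)$ and coefficients smaller than $N$ in absolute value. Their sum represents $x\varepsilon^{-n}$, and its norm is bounded by a polynomial in $n$.
\end{proof}

\subsection*{Pairs of states}
By \eqref{eq:Z} and \eqref{eq:Y}, for fixed $(p,T,k)$ as above and inputs with $t_i\neq0$,
\begin{equation}\label{eq:w}
w(Y)=\frac{s_0}{t(Y)}+\sum_{i=1}^3\mu_i(p,T,k)\,w(y_i)+\const.
\end{equation}
We remove the first term by running two constructions side by side. A \emph{pair} consists of two states $Y^+,Y^-$ with $t(Y^-)=-t(Y^+)\neq0$. Its \emph{value} is $W=w(Y^+)+w(Y^-)$. Let $\cW$ be the set of all values. By \eqref{eq:leaf}, the pairs $(y(\tau),y^-)$ and $(y(T^+),y(T^-))$ have values $-\delta$ and $-2\delta$.

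Given three pairs, apply the operation $Y$ to their first members and to their second members. Since $(-1)^3=-1$, the outputs form a pair. By \eqref{eq:w}, $\cW$ is therefore closed under
\begin{equation}\label{eq:W}
(W_1,W_2,W_3)\longmapsto\sum_{i=1}^3\mu_i(p,T,k)\,W_i+\const.
\end{equation}

\begin{lemma}\label{lem:coset}
$\cW$ contains a coset of $\delta\Lambda_0$.
\end{lemma}

\begin{proof}
Call $\nu$ a \emph{slope} if some map $F_\nu(W)=\nu W+\const$ preserves $\cW$. Then $0$ and $1$ are slopes, and so are products of slopes. Fixing two inputs in \eqref{eq:W} shows that all elements of $\cS$ are slopes. This includes all elements of $\pm\mu_*\cS$.

Use \eqref{eq:W} with parameters $(p_*,\tau,0)$, with inputs $F_{\mu_2}(W)$ and $F_{\mu_1}(W')$, and with a fixed third input. This shows that $\cW$ is closed under an operation
\[
W\oplus W'=\varepsilon(W+W')+\const.
\]
So if $\nu$ and $\nu'$ are slopes, so is $\varepsilon(\nu+\nu')$. Inductively, $\varepsilon^n$ times any sum of at most $2^n$ slopes is a slope. Lemma \ref{lem:short}, applied to $x/\mu_*$, now shows that every $x\in\Lambda_0$ is a slope. Finally,
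\[
F_x(-\delta)\oplus F_{-1}(F_x(-2\delta))=\varepsilon\delta x+\const,
\]
with a constant that does not depend on $x$. As $\varepsilon$ is a unit of $\Lambda_0$, the lemma follows.
\end{proof}

\subsection*{The contradiction}
From now on $\lambda_i$ and $c$ denote the values at $p_*$. Fix a state $y_0$ such that $t_0=t(y_0)$ is non-zero and divisible by $\delta$, for instance $y(T^+T^-)$. By \eqref{eq:pure} there are admissible tangles $T_1,T_2$ with $\gamma(T_i)=\lambda_it_0^2$. Given a pair $(Y^+,Y^-)$ of value $W$, put
\begin{gather*}
Y_1=Y(Y^+,y_0,y_0;p_*,T_1,0),\qquad Y_2=Y(Y^-,y_0,y_0;p_*,T_2,0),\\
Z=Z(Y_1,Y_2,y_0;p_*).
\end{gather*}
We have $t(Y_1)=\lambda_1ct_0^4\,t(Y^+)$ and $t(Y_2)=\lambda_2ct_0^4\,t(Y^-)$. So the terms involving $s_0$ cancel in $\lambda_1w(Y_1)+\lambda_2w(Y_2)$. Equations \eqref{eq:Z} and \eqref{eq:w} then give
\[
\frac{\gamma(Z)}{t(Y_1)\,t(Y_2)\,t_0}=\nu W+\const,\qquad\nu=\frac{\Delta\lambda_1}{c\,t_0^2}.
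\]
On the left, both numerator and denominator lie in $azR_0$, and the denominator is a unit of $\Lambda$. So the quotient lies in $\Lambda_0$ for every $W\in\cW$, by Lemma \ref{lem:units}. Comparing $W=-\delta$ with $W=-2\delta$ shows that $\nu\delta\in\Lambda_0$, and it is therefore a unit of $\Lambda_0$. By Lemma \ref{lem:coset}, the quotient takes every value in $\Lambda_0$. Choose the pair so that
\[
\gamma(Z)=0.
\]

It remains to see that $K(Z)$ is knotted. Cut it along the boundary of the copy of $T_1$ used to form $Y_1$. The tangle $T_1$ is incompressible by Lemma \ref{lem:incomp}(2). Let $O$ be the tangle on the other side.

Replace $T_1$ by a variable admissible tangle $T$, and let $Z_T$ be the result. Then $\gamma(Z_T)$ is an affine function of $\gamma(T)$ that vanishes at $\lambda_1t_0^2$. For $T=I$, the state $Y_1$ becomes a state in the span of $x_0$ and $x_A$, so its $s$-coefficient $s'$ is non-zero. By \eqref{eq:Z}, $\gamma(Z_I)=\lambda_1s'\,t(Y_2)\,t_0$. Hence the derivative of the affine function is
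\[
\vartheta=-s'\lambda_2\,c\,t_0^3\,t(Y^-).
\]

Write $O$ as a combination of the cap closure and the braid closure. On $E-\delta I$ these take the values $0$ and $\delta(1-\delta^2)$. Comparing with \eqref{eq:K}, the coefficient of the braid closure in $O$ is $az\vartheta$. This is non-zero and divisible by $\delta$, so $O$ is incompressible by Lemma \ref{lem:incomp}(2). Thus $K(Z)$ is non-trivial. This contradicts \eqref{eq:H} and proves Theorem \ref{thm:main}. \qed

\section{Satellite knots whose HOMFLY-PT polynomial is trivial}

Place the tangle $Z$ of Theorem \ref{thm:main} in a solid torus. Join its two right-hand ends to its two left-hand ends by an untwisted band running once around the core. Let $P$ be the resulting pattern. Then $P(U)$ is the cap closure of $Z$, which is the unknot.

If $Z$ is replaced by $I$, the band has two free ends, so the satellite of any companion becomes the unknot. Since $Z=I$ in the skein module, $H(P(K))=1$ for every $K$. Since $Z$ and $I$ differ by one crossing change, $P(K)$ has unknotting number at most one.

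Now let $K$ be non-trivial. The part of $P(K)$ outside $Z$ is a band tied in $K$, and it is incompressible by Lemma \ref{lem:incomp}(1). The tangle $Z$ is also incompressible, so $P(K)$ is non-trivial.

In particular $P$ does not lie in a ball in the solid torus. Its wrapping number is even and at most two, so it equals two. By Schubert's theorem \cite{Schubert}, the bridge number of $P(K)$ is at least twice that of $K$. So there are infinitely many distinct knots $P(K)$, and Corollary \ref{cor:satellite} follows. \qed

\end{document}
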